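# Polylogarithmic fluctuations for the random walk penalised by its range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weight an $N$-step simple random walk on $\mathbb Z^d$, $d\ge2$, by $e^{-\beta|\text{range}|}$. Its range is known to be a ball of radius $\rho\asymp N^{1/(d+2)}$, up to an error $\rho^{\epsilon}$ for some unspecified $\epsilon<1$. We prove that the error is at most a power of $\log N$ and at least $c\log N$. We also determine the square root of the local time at every site, up to a polylogarithmic error.

## 1. Introduction

Let $(S_k)$ be simple random walk on $\mathbb Z^d$ started at $0$, with law $\mathbf P$. Let $\mathcal R_N=\{S_0,\dots,S_N\}$ and $L_N(x)=\#\{k\le N:S_k=x\}$. For $\beta>0$ put
$$d\widetilde P_N=Z_N^{-1}e^{-\beta|\mathcal R_N|}\,d\mathbf P,\qquad Z_N=\mathbf E\,e^{-\beta|\mathcal R_N|}.$$
Let $\omega_d$ be the volume of the unit ball and $\Lambda$ its first Dirichlet eigenvalue. Let $\varphi\ge0$ be the $L^2$-normalised first eigenfunction, extended by zero. Set
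$$\rho=\Big(\frac{\Lambda N}{d^2\beta\,\omega_d}\Big)^{1/(d+2)} .$$

### Previous results

Donsker and Varadhan [DV] found the leading order of $\log Z_N$. Bolthausen [Bo] proved for $d=2$ that $\mathcal R_N$ lies between concentric balls of radii $(1\pm o(1))\rho$, and conjectured the same for $d\ge3$. Confinement for the Brownian analogue is due to Sznitman [Sz] and Povel [Po].

Berestycki and Cerf [BC] proved the conjecture, taking $\beta=1$. They also showed that the rescaled local time is within $O(\rho^{-1/800})$ of a translate of $\varphi^2$ in $L^1$.

Independently, Ding, Fukushima, Sun and Xu [DFSX1] (see also [DFSX2]) obtained radii $\rho\pm\rho^{\epsilon}$ for some $\epsilon\in(0,1)$, together with the bound $\rho^{d-1}(\log\rho)^C$ on the size of the boundary. To my knowledge these are the best known bounds. Identifying the scale of the fluctuations is raised as an open question in [DFSX1, Section 1].

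### New results

**Theorem 1.** Let $d\ge2$ and $\beta>0$. There are $a=a(d)$ and $c=c(d,\beta)>0$ such that the following holds for large $N$. With $\widetilde P_N$-probability at least $1-e^{-c(\log N)^2}$, there is $z\in\mathbb R^d$ with
$$B\big(z,\rho-(\log N)^a\big)\cap\mathbb Z^d\subset\mathcal R_N\subset B\big(z,\rho+(\log N)^a\big) \tag{1}$$
and
$$\sup_{x\in\mathbb Z^d}\Big|\sqrt{L_N(x)}-\sqrt{N\rho^{-d}}\;\varphi\Big(\frac{x-z}\rho\Big)\Big|\le(\log N)^a. \tag{2}$$

**Theorem 2.** There is $c=c(d,\beta)>0$ such that the following holds for large $N$. With $\widetilde P_N$-probability at least $1-N^{-c}$, there are no $z$ and $r$ for which
$$B(z,r-c\log N)\cap\mathbb Z^d\subset\mathcal R_N\subset B(z,r+c\log N).$$

So the fluctuations have size $(\log N)^{\Theta(1)}$, and the fluctuation exponent is $0$ in every dimension $d\ge2$. Also, (1) and (2) improve the $L^1$ rate of [BC] to $\rho^{-1}(\log N)^{a}$, although our bound on the exceptional probability is weaker than theirs. We do not determine the optimal power of the logarithm.

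### Method

We study the principal eigenfunction $u$ of a typical obstacle environment as an approximate solution of the one-phase Bernoulli free boundary problem. Replacing the environment in a ball of radius $r$ costs a surface entropy of order $r^{d-1}$. Comparisons of this kind cannot detect displacements below $\sqrt r$; the same threshold appears in Feldman's homogenisation result [F].

The new ingredient is to *translate* the environment inside a box by one lattice step. This preserves the surface entropy except along a set of codimension two. It gives a force balance with error $r^{d-2}$, up to logarithms (Proposition 9). Linearising this balance, we show that any error larger than a power of $\log N$ can be halved.

Several ingredients are adapted from earlier work. Environment switching is used in [DFSX1], and the quantitative Faber–Krahn inequality in [BC]. Lemma 6 follows Alt and Caffarelli [AC]. Combining a Caccioppoli inequality with the first variation follows Allard [Al]. Barriers for almost minimisers are used by De Silva and Savin [DS].

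## 2. Notation and standard facts

Throughout, $N$ is large and
$$\ell=\lceil(\log N)^2\rceil,\qquad K=\ell^3,\qquad m=\frac N{2d\beta}=\frac{d\,\omega_d}{2\Lambda}\rho^{d+2}.$$
Constants $c,C$ may depend on $d$, $\beta$ and fixed auxiliary functions. We write $X\preceq Y$ if $X\le C\ell^{a}Y$ for some $a$ depending only on $d$. The symbol $O^*(Y)$ denotes a quantity whose modulus is $\preceq Y$.

We work on the torus $\mathbb T=(\mathbb Z/\ell N\mathbb Z)^d$, which an $N$-step walk cannot distinguish from $\mathbb Z^d$. We tile it by *blocks*, which are cubes of side $\ell$. A *box* is a product of discrete intervals of lengths at most $N$. For $Y\subset\mathbb T$, let $\kappa(Y)$ be the least number of boxes with union $Y$. Let $\partial Y$ be the set of endpoints of edges joining $Y$ to $Y^c$.

The discrete operators are
$$\nabla_if(x)=f(x+e_i)-f(x),\qquad \Delta f(x)=\sum_{y\sim x}(f(y)-f(x)),\qquad P=I+\frac{\Delta}{2d}.$$
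We put $\mathcal E(f)=\sum|\nabla f|^2$ and $\|f\|^2=\sum f^2$. The continuum gradient and Laplacian are $D=(\partial_i)$ and $\Delta_c$.

An *$r$-bump* is a smooth function supported in a ball of radius $r$ whose derivatives of order $k$ are $O(r^{-k})$ for $0\le k\le d+4$.

We use the following facts.

* **(F1)** By the local limit theorem [LL, Chapter 2], $\|P^kf\|_\infty\le Ck^{-d/4}\|f\|$ for $1\le k\le N$. Moreover $(\rho^{-2}-\Delta)^{-1}(x,x)\le C\log N$, so $f(x)^2\le C\log N\,(\mathcal E(f)+\rho^{-2}\|f\|^2)$. The walk hits a given site at distance at most $s$ within $s^2$ steps with probability at least $cs^{-d}$.
* **(F2)** If $f\ge0$ and $\Delta f\ge0$ on $B(y,s)$, where $s\ge1$, then $f(y)\le Cs^{-d}\sum_{B(y,s)}f$. This follows by averaging [LL, Lemma 6.3.7] over radii.
* **(F3)** If $f$ vanishes somewhere in a box with sides at most $s$, then the sum of $f^2$ over the box is at most $Cs^{d+1}$ times the energy of $f$ in the box. This is Cauchy–Schwarz along paths.
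* **(F4)** The multilinear interpolation $\hat f$ of $f$ satisfies $\int|D\hat f|^2\le\mathcal E(f)$ and $\big|\|\hat f\|_{L^2}-\|f\|\big|\le C\mathcal E(f)^{1/2}$.
* **(F5)** [BDV] Let $\mathcal G\subset\mathbb R^d$ be open with volume $\omega_dr^d$, and put $\mathrm{as}(\mathcal G)=\inf_z|\mathcal G\triangle B(z,r)|/|\mathcal G|$. The first Dirichlet eigenvalue of $\mathcal G$ is at least $r^{-2}(\Lambda+c\,\mathrm{as}(\mathcal G)^2)$.

## 3. Stable environments

Under $\mathbb P$, let $A\subset\mathbb T$ contain each site independently with probability $e^{-\beta}$. Sites outside $A$ are *obstacles*, and subsets of $A$ are *vacant*. For every event $F$ of the walk,
$$Z_N\widetilde P_N(F)=\mathbb E\,\mathbf P(F,\ \mathcal R_N\subset A). \tag{3}$$

Let $\lambda(A)$ be the minimum of $\mathcal E(f)/\|f\|^2$ over $f$ supported in $A$, with $\lambda(\emptyset)=2d$. The operator $P_A=1_AP1_A$ has norm $1-\lambda(A)/2d$. Define
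$$W(A)=(1-\lambda(A)/2d)^N,\qquad d\nu=W\,d\mathbb P/\mathbb EW .$$
Note that $W$ is increasing in $A$.

For a box $Q$ and $e\in\{\pm e_i\}$, let $\pi_{Q,e}$ be the permutation of $\mathbb T$ that translates $Q$ cyclically by $e$ and fixes all other sites. A *modification* of $A$ is a set
$$A'=(\pi A\setminus Y_-)\cup Y_+,$$
where $\pi$ is the identity or some $\pi_{Q,e}$, $Y_-\subset\pi A$, and $Y_+\subset\mathbb T$. Its *cost* is
$$|Y_+|-|Y_-|+\ell\,\big(1+\kappa(Y_+)+\kappa(Y_-)\big).$$
Call $A$ *stable* if $W(A)>0$ and $W(A')\le e^{\beta\cdot\text{cost}}\,W(A)$ for every modification.

**Lemma 3.** $\nu(A\text{ is not stable})\le e^{-c\ell}$.

*Proof.* Fix $\pi$ and $Y_\pm$. The set $\pi A$ has the same law as $A$, and $A'$ is independent of $\pi A\cap Y_-$. Hence
$$\mathbb E[1_{Y_-\subset\pi A}W(A')]\le e^{-\beta|Y_-|}\,\mathbb EW(A\cup Y_+)\le e^{\beta(|Y_+|-|Y_-|)}\,\mathbb EW .$$
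So this triple violates stability with $\nu$-probability at most $e^{-\beta\ell k}$, where $k=1+\kappa(Y_+)+\kappa(Y_-)$. At most $N^{Ck}$ triples have a given value of $k$. Now sum over $k\ge1$. ∎

**Until the end of Section 7, $A$ is a fixed stable set.** All estimates are uniform in $A$.

Write $\lambda=\lambda(A)$, $\theta=1-\lambda/2d$ and $J(r)=m\Lambda r^{-2}+\omega_dr^d$. Then $J(r)/\rho^d$ is a fixed convex function of $r/\rho$, with a nondegenerate minimum at $1$.

Let $Y_+$ be the set of sites in $B(0,\rho)$. Then $\kappa(Y_+)\le C\rho^{d-1}$, and the test function $\varphi(\cdot/\rho)$ gives $\lambda(Y_+)\le\Lambda\rho^{-2}+C\rho^{-3}$. Since $W(A)\le e^{-\beta m\lambda}$, stability gives
$$m\lambda+|Y|\le J(\rho)+C\ell\rho^{d-1}+\ell\kappa(Y)\qquad\text{for all }Y\subset A. \tag{4}$$
In particular $\lambda\le C\rho^{-2}$. Also $A\ne\mathbb T$, so $\lambda>0$.

Let $u\ge0$ be a principal eigenfunction of $A$, extended by zero, with $\|u\|^2=m$. The function $\mu=(\Delta+\lambda)u$ is nonnegative and vanishes on $A$. Put $\mathcal E_\lambda(f)=\mathcal E(f)-\lambda\|f\|^2$, so that $\mathcal E_\lambda(u)=0$. Expanding squares gives, for any functions $\chi$ and $g$,
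$$\mathcal E_\lambda(\chi g)=-\langle\chi^2g,(\Delta+\lambda)g\rangle+\sum_{\text{edges }xy}(\chi(x)-\chi(y))^2g(x)g(y). \tag{5}$$
For a function $v$, write $\delta(v)=\big|\|v\|^2/m-1\big|$.

**Lemma 4.** Let $v$ be supported in a modification $A'$ of cost at most $X$, where $|X|\le C\rho^d$. If $\delta(v)\le1/2$, then
$$\mathcal E_\lambda(v)+X\ge-C(\delta(v)+\rho^{-2})|X|.$$

*Proof.* Stability gives
$$\lambda(A')-\lambda\ge-(2d-\lambda)(e^{\beta X/N}-1)=-\frac Xm\big(1+O(\rho^{-2})\big).$$
Combine this with $\mathcal E_\lambda(v)\ge(\lambda(A')-\lambda)\|v\|^2$. ∎

We record a special case. Let $Y$ be a union of vacant blocks with $|Y|\le C\rho^d$. Removing $Y$ has cost at most $\ell-|Y|/2$. So if $v$ is supported in $A\setminus Y$ and $\delta(v)$ is below a small constant, then
$$|Y|\le4\mathcal E_\lambda(v)+8\ell. \tag{6}$$

## 4. First estimates on the eigenfunction

**Lemma 5.** We have $u\le C\rho$, and $u$ is $\ell$-Lipschitz.

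*Proof.* Since $\theta u\le Pu$, (F1) with $k=\lfloor\rho^2\rfloor$ gives $u\le C\rho$.

For an obstacle $x$, let $v=u+\frac{\mu(x)}{2d}1_x$. Then $\mathcal E_\lambda(v)\le-\mu(x)^2/2d$ and $\delta(v)\le C\rho^{-d}$. Lemma 4 with $Y_+=\{x\}$ gives $b:=\max\mu\le C\sqrt\ell$.

Let $M=\|\nabla_iu\|_\infty$ and $g=(|\nabla_iu|-b)_+$. If $g(x)>0$, then $x$ and $x+e_i$ both lie in $A$, so $P\nabla_iu(x)=\theta\nabla_iu(x)$. Hence $g\le Pg+\lambda M/2d$ everywhere. Iterate this $k=\lfloor c\rho^2\rfloor$ times, with $c$ so small that $k\lambda\le d$. Since $\|g\|^2\le\lambda m\le C\rho^d$, (F1) gives $M-b\le C+M/2$. Thus $M\le C\sqrt\ell$. ∎

**Lemma 6.** There is $c_0\in(0,1)$ with the following property. If $x$ is a site, $K\le r\le c_0\rho$, and $u\le c_0r$ on $B(x,r)$, then $B(x,r)$ contains an obstacle and $u(x)\le K$.

*Proof.* Let $Y$ be the union of the vacant blocks inside $B(x,r/2)$. Take a $4/r$-Lipschitz cutoff $\chi$ equal to $0$ on $B(x,r/2)$ and to $1$ outside $B(x,3r/4)$. By (5), $\mathcal E_\lambda(\chi u)\le Cc_0^2r^d$. Also $\delta(\chi u)\le Cc_0^2$. So (6) gives $|Y|\le Cc_0^2r^d$, and the first claim follows if $c_0$ is small.

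By Lemma 5, every site of $B(x,r/4)$ with $u>d\ell^2$ lies in $Y$. For a site $y\in B(x,r/8)$, apply (F2) on $B(y,r/8)$ to $u+\lambda c_0r|\cdot-y|^2$. This gives
$$u(y)\le C\ell^2+Cc_0^3r\le c_0r/8 .$$
So the bound on $u$ holds again with $r/8$ in place of $r$. Repeat until the radius drops below $K$. ∎

Define
$$U=(u-K)_+,\qquad\Omega=\{u>K\},\qquad h=\max(1,u/2K),$$
$$q(x)=u(x)^21_{u(x)\le2K}+\frac1{h(x)}\sum_{y\sim x}(u(y)-u(x))^2 .$$
On $\partial\Omega$ we have $q\ge1$ and $h=1$.

**Lemma 7.** If $B$ is a ball of radius $r\in[1,C\rho]$, then $\sum_Bq\preceq r^{d-1}$. In particular $|\partial\Omega\cap B|\preceq r^{d-1}$.

*Proof.* Let $B'$ be the concentric ball of radius $r+d\ell$. Let $v=(u-3K)_+$ in $B'$ and $v=u$ elsewhere. Then $0\le\|u\|^2-\|v\|^2\preceq\rho r^d$, so $\delta(v)\preceq1/\rho$.

Let $\Sigma$ be the energy of $u$ on the edges inside $B'\cap\{u\le3K\}$. Each edge leaving $B'$ contributes $O^*(1)$ to $\mathcal E(v)$, so
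$$\mathcal E_\lambda(v)\le-\Sigma+O^*(r^{d-1}).$$
Let $Y$ be the union of the vacant blocks inside $B'\cap\{u\le3K\}$. By (6), $|Y|+\Sigma\preceq r^{d-1}$.

Every site of $B$ with $u\le2K$ lies in a block inside $B'\cap\{u\le3K\}$. That block either belongs to $Y$ or contains an obstacle, in which case (F3) applies. This bounds the sum of the first term of $q$.

For the second term, put $F=\log(1+u)$. Since $-F\Delta u=\lambda uF$, summation by parts gives
$$\sum_{\text{edges }xy\subset B'}(u(x)-u(y))(F(x)-F(y))=\lambda\sum_{B'}uF+O^*(r^{d-1})\preceq r^{d-1}.$$
Each summand on the left is at least $(u(x)-u(y))^2/(3Kh(x))$. ∎

### The reference profile

Let $\Phi$ be the multiple of $\varphi$ on the unit ball whose radial derivative at the boundary is $\Phi'(1)=-1$. Extend it to a smooth, radially nonincreasing function on $\mathbb R^d$ that is constant outside $B(0,2)$. We do this so that, for some $c_1\in(0,1/4)$, we have $\Delta_c\Phi+\Lambda\Phi=0$ and $\Phi'<0$ for $0<|y|\le1+2c_1$. Rellich's identity gives
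$$\int\Phi_+^2=\frac{d\omega_d}{2\Lambda}=m\rho^{-d-2}.$$
Put
$$R=\sqrt{\Lambda/\lambda},\qquad\phi=\phi_z=R\,\Phi\Big(\frac{\cdot-z}R\Big),\qquad\Gamma=\{x\in\mathbb R^d:|x-z|=R\}.$$
Then $(\Delta_c+\lambda)\phi=0$ in $B(z,(1+2c_1)R)$, and $|D\phi|=1$ on $\Gamma$. Also $|\phi|\asymp\min(\operatorname{dist}(\cdot,\Gamma),R)$.

We say that a function $f$ is *$H$-close to $\phi$* if
$$(\phi-H)_+\le f\le(\phi+H)_+\quad\text{on }\mathbb T.$$

**Lemma 8.**

(a) We have $R/\rho\to1$. For some $z$ and some $c_2=c_2(d)>0$, the function $U$ is $\rho^{1-c_2}$-close to $\phi_z$.

(b) If $K\le H\le\rho/\ell$ and $\|U-(\phi_z)_+\|_\infty\le H$, then $U$ is $CH$-close to $\phi_z$ and $|R-\rho|\le CH$.

*Proof.* Partition $\mathbb T$ into boxes with sides in $[s,2s]$, where $s=\lceil\rho^{1/(d+1)}\rceil$. Let $Y$ be the union of the vacant ones. Then $\ell\kappa(Y)\le|Y|\rho^{-1/2}$. By (4) and (F3),
$$|Y|\le C\rho^d,\qquad m\lambda+|Y|\le J(\rho)+C\rho^{d-1/2},\qquad\sum_{Y^c}u^2\le C\rho^{d+1}. \tag{7}$$
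Each coordinate projection of $Y$ misses an interval of length $\rho^2$. Cutting the torus at the midpoints of these intervals, we may work in $\mathbb R^d$.

Let $f$ be the multilinear interpolation of $(u-\sqrt\rho)_+$. Let $\mathcal G=\{f>0\}$, and write $|\mathcal G|=\omega_dr_0^d$. Since $u\le C\ell s$ off $Y$, we have $|\mathcal G|\le|Y|$. By (7) and (F4),
$$\int|Df|^2\le\lambda m,\qquad\int f^2=m\,(1+O(\rho^{-1/2})).$$
So (F5) gives
$$J(r_0)+cmr_0^{-2}\,\mathrm{as}(\mathcal G)^2\le m\lambda+|\mathcal G|+C\rho^{d-1/2}\le J(\rho)+C\rho^{d-1/2}.$$
It follows that $r_0/\rho-1$, $\mathrm{as}(\mathcal G)$ and $R/\rho-1$ are all $O(\rho^{-1/4})$. Hence $|\mathcal G\setminus B(z,R)|\le C\rho^{d-1/4}$ for some $z$.

As $f$ is $C\ell$-Lipschitz, this forces $f\le t:=\rho^{1-1/(5d)}$ outside $B(z,R)$. So $g=(f-t)_+$ belongs to $H^1_0(B(z,R))$. It satisfies $\int|Dg|^2\le\lambda m$ and $\int g^2=m(1+O(t/\rho))$. The ball $B(z,R)$ has first eigenvalue $\lambda$ and spectral gap at least $c\lambda$. Therefore
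$$\int(g-\phi_+)^2\le Cmt/\rho .$$
The Lipschitz bound gives $\|g-\phi_+\|_\infty^{d+2}\le C\ell^d\int(g-\phi_+)^2$. Thus $\|U-\phi_+\|_\infty\le\rho^{1-c}$ for some $c=c(d)>0$, and (a) will follow from (b).

To prove (b), let $x$ be a site at distance more than $2H/c_0$ from $B(z,R)$. Then $u\le2H$ on $B(x,2H/c_0)$, so $U(x)=0$ by Lemma 6. At all other sites $\phi\ge-CH$, so $U\le\phi_++H\le\phi+CH$. The lower bound $U\ge(\phi-H)_+$ is immediate. Finally, by (7),
$$m=\|U\|^2+O(K\rho^{d+1})=m(R/\rho)^{d+2}+O(H\rho^{d+1}),$$
which gives $|R-\rho|\le CH$. ∎

## 5. The force balance

Fix $e\in\{\pm e_i\}$. In this section a prime denotes translation by $e$, so that $f'(x)=f(x-e)$. Define
$$f_e=-(\mu+\mu')(u'-u)+1_\Omega'-1_\Omega .$$
This is a lattice version of the surface force $(|Du|^2-1)\times$ normal. Directly from the definition,
$$f_{-e}(x)=-f_e(x+e). \tag{8}$$

**Proposition 9.** If $\xi$ is an $r$-bump and $1\le r\le C\rho$, then $\big|\sum\xi f_e\big|\preceq r^{d-2}$.

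*Proof.* Let $Q$ be a box with sides $O(r)$. We first show that
$$\Big|\sum_Qf_e\Big|\preceq\mathrm{Err}(Q):=r^{d-2}+\sum_{x:\,\operatorname{dist}(x,Q)\le C}\frac{q(x)}{h(x)}\,1_{\operatorname{dist}(x,\partial Q)\le Ch(x)}. \tag{9}$$

*The modification.* The back and front faces of $Q$ are
$$F_+=\{x\in Q:x-e\notin Q\},\qquad F_-=\{x\in Q:x+e\notin Q\}.$$
Take
$$\pi=\pi_{Q,e},\qquad Y_-=\pi(\Omega\cap F_-),\qquad Y_+=(\Omega+e)\cap F_+ .$$
Both $Y_\pm$ lie in $F_+$. The modified set agrees with $A$ off $Q$, agrees with $A+e$ on $Q\setminus F_+$, and contains $Y_+$.

Telescoping along lines gives $|Y_+|-|Y_-|=\sum_Q(1_\Omega'-1_\Omega)$. The sets $Y_\pm$ are translates of $\Omega\cap(F_+-e)$ and $\Omega\cap F_-$. Split the latter into maximal segments in one coordinate direction orthogonal to $e$. Each segment ends on the rim of the face or at a site of $\partial\Omega$. Hence $\kappa(Y_\pm)\le C\,\mathrm{Err}(Q)$, and the cost $X$ satisfies
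$$X=\sum_Q(1_\Omega'-1_\Omega)+O^*(\mathrm{Err}(Q)),\qquad|X|\preceq r^{d-1}.$$

*The test function.* Let
$$\chi=\min\{1,\operatorname{dist}(\cdot,Q^c)/h\},\qquad g=u'-u,\qquad v_0=u+\chi g .$$
Then $\chi=1_Q$ on $\{u\le2K\}$. This set contains $\{u'\le K\}$ and the supports of $\mu$ and $\mu'$. Let $v=0$ on $F_+\setminus Y_+$ and $v=v_0$ elsewhere. Then $v$ is supported in the modified set. Since $|v-u|\le2K1_Q$, we have $\delta(v)\preceq1/\rho$.

By (5), and because $\chi=1_Q$ on the supports of $\mu$ and $\mu'$,
$$\mathcal E_\lambda(v_0)=-2\langle\mu,\chi g\rangle+\mathcal E_\lambda(\chi g)=-\sum_Q(\mu+\mu')g+\sum_{\text{edges }xy}(\chi(x)-\chi(y))^2g(x)g(y).$$
The function $h\ge1$ is $\frac12$-Lipschitz. So $|\chi(x)-\chi(y)|\le C/h(x)$ on every edge, and this difference vanishes unless $\operatorname{dist}(x,\partial Q)\le Ch(x)$. As $g^2\le hq$, the last sum is $O(\mathrm{Err}(Q))$.

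The terms of $\mathcal E_\lambda$ that change when $v_0$ is replaced by $v$ involve only values of $u$ within distance $2$ of $F_+\setminus Y_+$. At those sites $u\le2K$, so $u^2\le q/h$. Hence $\mathcal E_\lambda(v)-\mathcal E_\lambda(v_0)=O(\mathrm{Err}(Q))$.

Altogether $\mathcal E_\lambda(v)+X=\sum_Qf_e+O^*(\mathrm{Err}(Q))$. Lemma 4 bounds the left side below by $-O^*(r^{d-1}/\rho)$. This proves the lower bound on $\sum_Qf_e$ in (9). For the upper bound, apply the lower bound to $-e$ and $Q-e$, and use (8).

*Averaging.* Choose coordinates so that the sites where $\xi\ne0$ lie in $\{1,\dots,n\}^d$, with $n\asymp r$. For every $\mathbf a\in\{-n,\dots,0\}^d$,
$$\xi=(-1)^d\sum_{\mathbf b\in\{0,\dots,n\}^d}(\nabla_1\cdots\nabla_d\xi)(\mathbf b)\,1_{[\mathbf a,\mathbf b]} .$$
The coefficients are $O(r^{-d})$. So $|\sum\xi f_e|$ is $\preceq$ the average of $\mathrm{Err}([\mathbf a,\mathbf b])$ over uniform $\mathbf a$ and $\mathbf b$. A given site $x$ is within $Ch(x)$ of the boundary of this random box with probability at most $Ch(x)/r$. The average is therefore at most
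$$r^{d-2}+Cr^{-1}\sum_{B(0,Cr)}q\preceq r^{d-2},$$
by Lemma 7. ∎

## 6. Linearisation

In this section we assume:

* $U$ is $H$-close to $\phi=\phi_z$, where $K\le H\le C\rho^{1-c_2}$;
* $B=B(x_0,r)$, where $x_0\in\Gamma$ and $\ell H\le r\le C\rho$.

Let $\mathcal L=\{|\phi|\le H\}$. This layer lies within distance $CH$ of $\Gamma$ and has at most $CHr^{d-1}$ sites in $B$. On it, $|D\phi|^2=1+O(H/\rho)$. The positivity sets of two $H$-close functions differ only inside $\mathcal L$.

Call $V$ a *competitor in $B$* if it is $H$-close to $\phi$, is $C\ell$-Lipschitz, equals $U$ outside $B(x_0,r/2)$, and satisfies $|\partial\{V>0\}\cap B|\preceq r^{d-1}$.

A *perturbed profile* is a function $\psi=\phi+Hb((\cdot-x_0)/r)$, where $b$ is a fixed smooth function. Near $\Gamma$ its radial derivative in $B$ is $-1+o(1)$. So its zero set there is a Lipschitz radial graph, and
$$|\partial\{\psi>0\}\cap B|\le Cr^{d-1}. \tag{10}$$

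**Lemma 10.** For a competitor $V$ and a perturbed profile $\psi$, put
$$\begin{aligned}
I_1&=\sum_B\big(1_\Omega|\nabla(U-\psi)|^2-1_{V>0}|\nabla(V-\psi)|^2\big),\\
I_2&=\sum_B(1_\Omega-1_{V>0})(1-|D\psi|^2),\\
I_3&=-2\sum_B(U-V)(\Delta_c+\lambda)\psi .
\end{aligned}$$
Then $I_1+I_2+I_3\le CH^2r^{d-1}/\rho+O^*(r^{d-1})$.

*Proof.* Take $\pi=\mathrm{id}$, $Y_-=\Omega\cap B$ and $Y_+=\{V>0\}\cap B$. Splitting these sets into maximal segments shows that $\kappa(Y_\pm)\preceq r^{d-1}$. Also $|Y_+\triangle Y_-|\le CHr^{d-1}$.

Let $v=V$ in $B$ and $v=u$ elsewhere. It is supported in the modified set, and $\delta(v)\le CH/\rho$. Since $|\nabla_iU|\le|\nabla_iu|$ and $\lambda(u^2-U^2)\le CK/\rho$,
$$\mathcal E_\lambda(v)=\mathcal E_\lambda(v)-\mathcal E_\lambda(u)\le\mathcal E_\lambda(V)-\mathcal E_\lambda(U)+O^*(r^{d-1}).$$
Lemma 4 now gives
$$\mathcal E_\lambda(U)-\mathcal E_\lambda(V)+\sum_B(1_\Omega-1_{V>0})\le CH^2r^{d-1}/\rho+O^*(r^{d-1}). \tag{11}$$

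Expanding around $\psi$, we get
$$\begin{aligned}\mathcal E_\lambda(U)-\mathcal E_\lambda(V)={}&\sum_B\big(|\nabla(U-\psi)|^2-|\nabla(V-\psi)|^2\big)\\&-\lambda\sum_B\big((U-\psi)^2-(V-\psi)^2\big)-2\sum_B(U-V)(\Delta+\lambda)\psi .\end{aligned}$$
Where $U\ne V$, both functions are within $CH$ of $\psi$. So the middle term is $O(H^2r^d/\rho^2)$. The last term is $I_3+O(Hr^{d-2})$, because $(\Delta-\Delta_c)\psi=O(r^{-2})$.

For $f\in\{U,V\}$, we have $\nabla(f-\psi)=-\nabla\psi$ on $\{f=0\}\setminus\partial\{f>0\}$. So the first term equals
$$I_1-\sum_B(1_\Omega-1_{V>0})|\nabla\psi|^2+O^*(r^{d-1}).$$
Replacing $\nabla\psi$ by $D\psi$ here costs $O(Hr^{d-2})$. Substitute these expressions into (11). ∎

**Lemma 11 (Caccioppoli inequality).** Let $G=\nabla u-1_\Omega D\phi$. Then
$$\sum_B|G|^2\le CH^2r^{d-2}+O^*(r^{d-1}).$$

*Proof.* Let $\zeta=Hb((\cdot-x_0)/r)$, where $b$ is smooth, $0\le b\le1$, $b=0$ on $B(0,2)$, and $b=1$ outside $B(0,3)$. Let $V$ be the median of $(\phi-\zeta)_+$, $U$ and $(\phi+\zeta)_+$. By Lemma 7 and (10), it is a competitor in $B(x_0,6r)$.

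Apply Lemma 10 in that ball with $\psi=\phi$. Then $I_3=0$ and $|I_2|\le CH^2r^{d-1}/\rho$.

Let $x\in\{V>0\}$ be a site outside $\partial\Omega\cup\partial\{V>0\}$. At $x$ and its neighbours, $V-\phi$ is the median of $-\zeta$, $U-\phi$ and $\zeta$ if $x\in\Omega$, and it equals $-\zeta$ otherwise. So at $x$,
$$|\nabla(V-\phi)|^2\le1_\Omega|\nabla(U-\phi)|^2+CH^2/r^2,$$
and the left side vanishes if $x\in B$. Hence
$$\sum_{B\cap\Omega}|\nabla(U-\phi)|^2\le I_1+CH^2r^{d-2}+O^*(r^{d-1})\le CH^2r^{d-2}+O^*(r^{d-1}).$$
On $\Omega\setminus\partial\Omega$ we have $G=\nabla(U-\phi)+O(1/\rho)$. Elsewhere $|G|^2\le Cq$, and Lemma 7 applies. ∎

Put $w=U-\phi_+$, so that $|w|\le H$. With $\partial_n$ the outward radial derivative, define the Robin operator
$$\mathcal B\psi=\partial_n\psi+\frac{d-1}R\,\psi\quad\text{on }\Gamma .$$

**Proposition 12.** Let $\psi$ be an $r$-bump supported in $B\cap\{R/2\le|x-z|\le(1+c_1)R\}$. Then
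$$r^{2-d}\Big|\sum w\,(\Delta_c+\lambda)\psi\Big|\le C\frac{H^2}r+CHr\sup_\Gamma|\mathcal B\psi|+O^*(1). \tag{12}$$

*Proof.* Let $p=D\phi$ and $\xi=\psi\,p/|p|^2$. The components of $\xi$ are $r$-bumps, and $p\cdot\xi=\psi$.

*An exact identity.* For $e=e_i$, let $u'=u(\cdot-e_i)$ and $g=u'-u$. In $\sum\xi_if_{e_i}$, write $\mu+\mu'=(\Delta+\lambda)(u+u')$ and sum by parts, using
$$\nabla_j(\xi_ig)=\xi_i\nabla_jg+g(\cdot+e_j)\nabla_j\xi_i,\qquad\nabla(u+u')\cdot\nabla g=|\nabla u'|^2-|\nabla u|^2 .$$
This gives $\sum_i\sum_x\xi_if_{e_i}=\sum_x\sum_{i,j}\Theta_{ij}\nabla_j\xi_i$, where
$$\Theta_{ij}(x)=\delta_{ij}\big(|\nabla u|^2-\lambda u^2+1_\Omega\big)(x)-\big(\nabla_ju(x)+\nabla_ju(x-e_i)\big)\nabla_iu(x+e_j-e_i).$$
Since $\Theta_{ij}=O^*(1)$ and $\nabla_j\xi_i-\partial_j\xi_i=O(r^{-2})$, Proposition 9 yields
$$\sum_x\sum_{i,j}\Theta_{ij}\,\partial_j\xi_i=O^*(r^{d-2}). \tag{13}$$

*Expansion.* Let $x$ be at distance more than $3$ from $\partial\Omega$, and let $y,\bar y$ be sites within distance $2$ of $x$. With $p$ and $1_\Omega$ evaluated at $x$,
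$$\nabla_ju(y)\nabla_iu(\bar y)=p_j\nabla_iU(\bar y)+p_i\nabla_jU(y)-1_\Omega p_ip_j+O\big(|G(y)|^2+|G(\bar y)|^2+\rho^{-2}\big).$$
At the $O^*(r^{d-1})$ remaining sites of $B$, the same formula holds with error $O^*(1)$. Also,
$$\lambda u^2=2\lambda\phi U-\lambda1_\Omega\phi^2+O(H^2\rho^{-2}+K/\rho).$$
Insert these expansions into (13). By Lemma 11, the errors contribute $O(H^2r^{d-3})+O^*(r^{d-2})$.

Next, sum by parts in the terms containing $\nabla U$. Their coefficients have second derivatives $O(r^{-3})$, and $U\le Cr$ near $B$. So replacing shifted differences of the coefficients by derivatives costs $O(r^{d-2})$. The resulting coefficient of $U$ is
$$-2\operatorname{div}(p\operatorname{div}\xi)-2\lambda\phi\operatorname{div}\xi+2\sum_{i,j}\big[\partial_i(p_j\partial_j\xi_i)+\partial_j(p_i\partial_j\xi_i)\big].$$
Because $\operatorname{div}p=-\lambda\phi$ and $\Delta_cp=-\lambda p$, this equals
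$$4\sum_{i,j}\partial_jp_i\,\partial_j\xi_i+2p\cdot\Delta_c\xi=2(\Delta_c+\lambda)\psi .$$
The coefficient of $1_\Omega$ is $\alpha=\sum_{i,j}M_{ij}\partial_j\xi_i$, where
$$M_{ij}=\delta_{ij}(1-|p|^2+\lambda\phi^2)+2p_ip_j .$$
We have shown that
$$2\sum U(\Delta_c+\lambda)\psi+\sum1_\Omega\,\alpha=O(H^2r^{d-3})+O^*(r^{d-2}). \tag{14}$$

*Subtracting the profile.* Green's formula gives $\int\phi_+(\Delta_c+\lambda)\psi=\int_\Gamma\psi$. Since $\sum_j\partial_jM_{ij}=0$, the divergence theorem gives $\int_{\{\phi>0\}}\alpha=-2\int_\Gamma\psi$. Passing to Riemann sums,
$$2\sum\phi_+(\Delta_c+\lambda)\psi+\sum1_{\phi>0}\,\alpha=O(r^{d-2}). \tag{15}$$
On $\Gamma$ we have $\partial_n\phi=-1$ and $\partial_n^2\phi=(d-1)/R$. Hence, on $\Gamma$,
$$\alpha=2\,\partial_n(\psi/\partial_n\phi)=-2\mathcal B\psi .$$
Since $|D\alpha|\le Cr^{-2}$,
$$\Big|\sum(1_\Omega-1_{\phi>0})\alpha\Big|\le\sum_{\mathcal L\cap B}|\alpha|\le CHr^{d-1}\Big(\sup_\Gamma|\mathcal B\psi|+\frac H{r^2}\Big).$$
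Subtracting (15) from (14) proves (12). ∎

There is a simpler interior estimate. Let $\psi$ be an $s$-bump supported in $\{\phi>2H\}$, for any $s\in[1,C\rho]$. Near its support $w=u-K-\phi$, so $(\Delta+\lambda)w=O(K\rho^{-2})$ there. Since $(\Delta-\Delta_c)\psi=O(s^{-4})$,
$$s^{2-d}\Big|\sum w\,(\Delta_c+\lambda)\psi\Big|\le C(K+Hs^{-2}). \tag{16}$$

## 7. Halving the error

**Proposition 13.** There is $a_2=a_2(d)$ such that the following holds for large $N$ and every stable $A$. If $U$ is $H$-close to some $\phi_z$ and $\ell^{a_2}\le H\le\rho^{1-c_2}$, then $U$ is $H/2$-close to some $\phi_{z'}$.

*Proof.* Let $a_1=a_1(d)\ge3$ be an exponent valid for all the $O^*$ terms used below, and put $a_2=a_1+2d+2$. Suppose there are counterexamples along a sequence $N\to\infty$. We will show that, along a subsequence, $U$ is $o(H)$-close to some $\phi_{z'}$. This is a contradiction.

**Step 1: choosing the centre.** The functions $y\mapsto w(\lfloor z+Ry\rfloor)/H$ on $B(0,3)$ are bounded by $1$. Along a subsequence they converge weak-$*$ to a function $w_\infty$ supported in the closed unit ball.

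Let $\Psi$ be an eigenfunction of $-\Delta_c$ on the unit ball with boundary condition $\partial_n\Psi+(d-1)\Psi=0$. It is smooth up to the boundary, so we may extend it to a function in $C_c^\infty(B(0,1+c_1))$. Split it into a part supported in $\{|y|<3/4\}$ and a part supported in $\{|y|>1/2\}$. After rescaling, apply (16) to the first part, and (12) with $r=3R$ to the second. Dividing by $H$ and passing to the limit gives
$$\int w_\infty(\Delta_c+\Lambda)\Psi=0 .$$
The Robin eigenfunctions form an orthonormal basis, so $w_\infty$ lies in the Robin eigenspace of eigenvalue $\Lambda$.

This eigenspace is spanned by $\partial_1\Phi,\dots,\partial_d\Phi$. To see this, decompose into spherical harmonics.

* In degree $0$, the only candidate is $\Phi$, which violates the boundary condition.
* In degree $1$, the radial part $\Phi'$ satisfies $\Phi''(1)+(d-1)\Phi'(1)=0$ and has constant sign. So $\Lambda$ is the lowest eigenvalue in this degree.
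* In degrees at least $2$, the angular term in the Rayleigh quotient is strictly larger. So all eigenvalues exceed $\Lambda$.

Thus $w_\infty=-\mathbf v\cdot D\Phi$ on the unit ball, for some $\mathbf v$ with $|\mathbf v|\le C$. Put $z'=z+H\mathbf v$. Then
$$\phi_{z'}-\phi_z=-H\mathbf v\cdot D\phi_z+O(H^2/\rho).$$
Replacing $z$ by $z'$ and $H$ by $CH$, we may assume that $w_\infty=0$.

**Step 2: away from the sphere.** Put $T=\ell H$, which is $o(\rho)$. We claim that $w=o(H)$ uniformly on $\{|x-z|\le R-T\}$.

Fix a smooth radial probability density $\eta$ supported in $B(0,1)$. Put
$$\eta_r=r^{-d}\eta(\cdot/r),\qquad w_r(x)=\sum_yw(y)\eta_r(y-x).$$
By Newton's theorem, there is a smooth radial function $\gamma$ supported in $B(0,2)$ with $\Delta_c\gamma=\eta_1-\eta_2$. Writing $\gamma_{x,r}=\gamma((\cdot-x)/r)$, we have
$$w_r(x)-w_{2r}(x)=r^{2-d}\sum w\,(\Delta_c+\lambda)\gamma_{x,r}+O(Hr^2/R^2). \tag{17}$$

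Fix a small $\sigma>0$. Let $x$ be a site at depth $t=R-|x-z|\ge T$. If $t>4\sigma R$, put $\bar w_r=w_r(x)$. Otherwise let $x_0$ be the point of $\Gamma$ nearest to $x$, and put
$$x^*=2x_0-x,\qquad\bar w_r=w_r(x)+w_r(x^*).$$
Consider the radii $r=2^k\sqrt H<\sigma R$, for $k\ge0$.

If $r\le t/4$, any terms at $x^*$ vanish. Then (16) and (17) give
$$|\bar w_r-\bar w_{2r}|\le C(K+Hr/R).$$

If $r>t/4$, then $\psi=\gamma_{x,r}+\gamma_{x^*,r}$ is a $6r$-bump supported in $B(x_0,6r)$, and $6r\ge\ell H$. It is symmetric about the tangent plane to $\Gamma$ at $x_0$. On its support, $\Gamma$ is within $Cr^2/R$ of that plane, and the two normals differ by at most $Cr/R$. Hence $|\mathcal B\psi|\le C/R$. Now (12) and (17) give
$$|\bar w_r-\bar w_{2r}|\le C(H^2/r+Hr/R+\ell^{a_1}).$$

The sum of these increments over all our radii is at most $C(H/\ell+\sigma H+\ell^{a_1+1})$. At the smallest radius, the Lipschitz bound gives
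$$\bar w_{\sqrt H}=w(x)+O(\ell\sqrt H).$$
For $r\in[\sigma R,2\sigma R]$ we have $\bar w_r=o(H)$ uniformly in $x$, because $w_\infty=0$ and the rescaled test functions form a compact family. So $|w(x)|\le C\sigma H+o(H)$. As $\sigma$ is arbitrary, the claim follows.

**Step 3: near the sphere.** Fix $\varepsilon\in(0,1)$ and $x_0\in\Gamma$. In this step constants may depend on $\varepsilon$, but not on $x_0$. Use orthonormal coordinates $y=(y',y_d)$ for $(x-x_0)/T$, with $y_d$ along the inward normal. Put
$$b(y)=\varepsilon\big(9d+4+|y'|^2-d\,y_d^2-y_d\big),\qquad\psi^\pm=\phi\pm Hb(y),$$
$$\mathcal Z=\{|y'|<2/\sqrt\varepsilon,\ |y_d|<2\}.$$
Then $\Delta_cb=-2\varepsilon$, and $b\ge\varepsilon(1+|y'|^2)$ for $|y_d|\le3$.

At all sites within distance $2$ of the boundary of $\mathcal Z$, we have $(\psi^-)_+\le U\le(\psi^+)_+$. On the lateral side this holds because $b\ge1$. Near $y_d=-2$ all three functions vanish. Near $y_d=2$ it follows from Step 2.

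Define
$$V^+=\min(U,(\psi^+)_+),\qquad V^-=\max(U,\psi^-)\qquad\text{in }\mathcal Z,$$
and $V^\pm=U$ elsewhere. Both functions lie between $U$ and $\phi_+$. By Lemma 7 and (10), they are competitors in $B(x_0,r)$ with $r=10T/\sqrt\varepsilon$. We apply Lemma 10 to $(V,\psi)=(V^\pm,\psi^\pm)$ and bound its three terms from below.

*The term $I_1$.* On $\mathcal Z\cap\{V>0\}$, the function $V-\psi$ equals $\min(U-\psi,0)$ for the sign $+$, and $\max(U-\psi,0)$ for the sign $-$. It vanishes at the points of this set outside $\Omega$. So the summand of $I_1$ is nonnegative off $\partial\Omega\cup\partial\{V>0\}$. Hence $I_1\ge-O^*(T^{d-1})$.

*The term $I_2$.* On $\mathcal Z\cap\mathcal L$ we have $y_d=o(1)$, and $D\phi$ is within $o(1)$ of the inward normal at $x_0$. So
$$|D\psi^\pm|^2=1\mp\frac{2\varepsilon+o(1)}\ell+O(\ell^{-2}+H/\rho).$$
Thus $\pm(1-|D\psi^\pm|^2)\ge0$ there. Since $V^+\le U\le V^-$, we get $I_2\ge0$.

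*The term $I_3$.* In $\mathcal Z$ we have $(\Delta_c+\lambda)\psi^\pm=\mp(2\varepsilon+o(1))HT^{-2}$. So
$$I_3\ge\varepsilon HT^{-2}\sum|U-V| .$$

Lemma 10 therefore gives
$$\sum|U-V|\le C\ell^{d+1}H^{d+1}\Big(\frac{\ell^{a_1}}H+\frac H\rho\Big).$$
Since $U-V$ is $C\ell$-Lipschitz,
$$\|U-V\|_\infty^{d+1}\le C\ell^d\sum|U-V|=o(H^{d+1}),$$
by the choice of $a_2$.

At a site with $y'=0$ and $|y_d|\le1$, we conclude that $|w|\le(9d+5)\varepsilon H+o(H)$. Every site within distance $T$ of $\Gamma$ has this form for some $x_0$. Farther inside, Step 2 applies, and farther outside $w=0$. As $\varepsilon$ is arbitrary, $\|w\|_\infty=o(H)$. By Lemma 8(b), $U$ is $o(H)$-close to $\phi$. ∎

**Corollary 14.** There is $\ell_1=\ell^{a_3}$, with $a_3=a_3(d)\in\mathbb N$, such that for every stable $A$ there is a point $z$ with the following properties.

(i) $|u(x)-\rho\,\Phi_+((x-z)/\rho)|\le\ell_1$ for all $x\in\mathbb T$.

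(ii) Every site outside $B(z,\rho+\ell_1)$ is within distance $\ell_1$ of an obstacle.

*Proof.* Start from Lemma 8(a) and iterate Proposition 13. This shows that $U$ is $\ell^{a_2}$-close to some $\phi_z$. By Lemma 8(b), $|R-\rho|\le C\ell^{a_2}$, and (i) follows. Lemma 6 with $r=K/c_0$ gives (ii). ∎

## 8. Proof of Theorem 1

For every $A$ we have
$$\mathbf P(\mathcal R_N\subset A)\le|\mathbb T|^{1/2}W(A).$$
By translation invariance, and because $1_A$ dominates the $\ell^2$-normalised principal eigenfunction,
$$Z_N=|\mathbb T|^{-1}\,\mathbb E\langle1_A,P_A^N1_A\rangle\ge|\mathbb T|^{-1}\,\mathbb EW .$$
Let $F$ be the event that the conclusion of Theorem 1 fails. By (3) and Lemma 3, it suffices to prove that
$$\mathbf P(F,\ \mathcal R_N\subset A)\le N^Ce^{-c\ell}\,W(A)\qquad\text{for every stable }A. \tag{18}$$
Fix a stable $A$, and let $z$ be given by Corollary 14.

**Confinement.** Let $k_0=\ell\,\ell_1^{d+2}$, and let $x$ be a site with $|x-z|>\rho+\ell_1+k_0$. By Corollary 14(ii) and (F1), a walk from $x$ avoids the obstacles for $k_0$ steps with probability at most $e^{-c\ell}$. So for $j\ge k_0$,
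$$\|P_A^j1_x\|\le\theta^{j-k_0}e^{-c\ell}\le2\theta^je^{-c\ell}.$$
For each $j\le N$, one of $j$ and $N-j$ exceeds $k_0$. Hence
$$\mathbf P(S_j=x,\ \mathcal R_N\subset A)\le|\mathbb T|^{1/2}\,\|P_A^j1_x\|\,\|P_A^{N-j}1_x\|\le N^Ce^{-c\ell}W(A).$$
Summing over $j$ and $x$ gives the outer inclusion in (1), outside an event satisfying the bound in (18).

**Spectral gap.** Let $g$ be supported in $A$. By Corollary 14(ii) and (F3), the sum of $g^2$ outside $B(z,\rho+\ell_1)$ is $\preceq\mathcal E(g)$.

Take a $C\rho^{-1/2}$-Lipschitz cutoff $\chi$ equal to $1$ on $B(z,\rho+2\ell_1)$ and to $0$ outside $B(z,\rho+\sqrt\rho)$. If $\mathcal E(g)\le C\rho^{-2}\|g\|^2$, then
$$\|\chi g\|=(1-o(1))\|g\|,\qquad\mathcal E(\chi g)\le(1+o(1))\mathcal E(g).$$
Let $\Lambda_2>\Lambda$ be the second Dirichlet eigenvalue of the unit ball. By (F4) and the min–max principle, the second eigenvalue of $A$ is at least $(\Lambda_2-o(1))\rho^{-2}$. On the other hand, $\lambda=(\Lambda+o(1))\rho^{-2}$. Together with (F1), this gives
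$$\|g\|^2\le C\rho^2\,\mathcal E_\lambda(g),\qquad\|g\|_\infty^2\le C\log N\;\mathcal E_\lambda(g) \tag{19}$$
for all $g\perp u$ supported in $A$.

**Local times.** Fix a site $x$ and a real $s$ with $|s|\le1/\ell$. Put
$$\bar L=\frac{Nu(x)^2}m,\qquad\tau=1-e^{-s},\qquad\alpha=(\tau+\ell\tau^2)\frac{u(x)^2}m .$$
By Lemma 5, $|\alpha|\le C\rho^{-d}/\ell=o(\rho^{-2})$.

Let $f$ be supported in $A$, and write $f=tu+g$ with $g\perp u$. By Young's inequality and (19),
$$\tau f(x)^2\le\alpha\big(\|f\|^2-\|g\|^2\big)+\frac3\ell g(x)^2\le\alpha\|f\|^2+o(1)\,\mathcal E_\lambda(g).$$
Since $\langle f,Pf\rangle=\theta\|f\|^2-\mathcal E_\lambda(g)/2d$, it follows that
$$\langle f,Pf\rangle\le\frac\theta{1-\alpha}\big(\|f\|^2-\tau f(x)^2\big).$$
So the matrix $e^{s1_x/2}P_Ae^{s1_x/2}$, which is symmetric with nonnegative entries, has norm at most $\theta/(1-\alpha)$. Therefore
$$\mathbf E\big[e^{sL_N(x)};\ \mathcal R_N\subset A\big]\le N^CW(A)\exp\big(s\bar L+C\ell s^2\bar L\big).$$
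Taking $s=\pm(\ell+\sqrt{\bar L})^{-1}$ gives
$$\mathbf P\Big(|L_N(x)-\bar L|>\ell^2\big(\ell+\sqrt{\bar L}\big),\ \mathcal R_N\subset A\Big)\le N^Ce^{C\ell-\ell^2}W(A).$$
Take a union bound over $x$. Outside an event satisfying the bound in (18), we then have $|\sqrt{L_N(x)}-\sqrt{N/m}\,u(x)|\le2\ell^2$ at every site.

Since $\sqrt{N/m}\,\rho\,\Phi_+=\sqrt{N\rho^{-d}}\,\varphi$, Corollary 14(i) gives (2). Inside $B(z,\rho)$ we have
$$\sqrt{N\rho^{-d}}\,\varphi\Big(\frac{x-z}\rho\Big)\ge c\,(\rho-|x-z|).$$
So (2) implies the inner inclusion in (1), after increasing $a$.

Finally, $0\in\mathcal R_N\subset[-N,N]^d$, so these statements lift from $\mathbb T$ to $\mathbb Z^d$. This proves (18) and Theorem 1. ∎

## 9. Proof of Theorem 2

Let $n=\lceil c\log N\rceil$ and $k=100n$. Let $\mathcal F$ be the set of $N$-step paths $\gamma$ whose range satisfies
$$B(z,r-n)\cap\mathbb Z^d\subset\mathcal R(\gamma)\subset B(z,r+n)$$
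for some $z$ and some $r\in[\rho/2,2\rho]$. Fix such a pair $(z,r)$ for each $\gamma\in\mathcal F$. By Theorem 1, other radii contribute probability at most $e^{-c(\log N)^2}$.

There are at least $c'\rho^{d-1}$ lattice lines parallel to $e_1$ that pass within distance $r/2$ of $z$. Given such a line, let $x$ be the point of $\mathcal R(\gamma)$ on it with the largest first coordinate. At the first visit of $\gamma$ to $x$, insert a straight excursion to $y=x+ke_1$ and back.

The new path has $N+2k$ steps and visits exactly $k$ new sites. Since $|x-z|\ge r-n-1$ and $(x-z)\cdot e_1\ge|x-z|/2$, we have $|y-z|\ge r+40n$.

We claim that the map from pairs (path, line) to new paths is injective. Suppose the same new path arises from $\tilde\gamma\in\mathcal F$, with data $(\tilde z,\tilde r)$. Then at most $k$ sites of $B(\tilde z,\tilde r-n)$ lie outside $B(z,r+n)$. This forces
$$|z-\tilde z|+\tilde r<r+3n,$$
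since otherwise that set difference contains a ball of radius $n/2$, which has more than $k$ sites.

So $\mathcal R(\tilde\gamma)\subset B(z,r+4n)$, and $y$ lies on the excursion inserted into $\tilde\gamma$. The two lines therefore coincide. The two tips coincide as well, since each is the last visited point on that line. The tip is visited exactly once, so deleting the $2k$ steps around that visit recovers $\gamma=\tilde\gamma$.

Summing the weights of the new paths gives
$$Z_N\ge Z_{N+2k}\ge c'\rho^{d-1}(2d)^{-2k}e^{-\beta k}\,Z_N\,\widetilde P_N(\mathcal F).$$
For small $c$, this yields $\widetilde P_N(\mathcal F)\le\rho^{-1/2}$. ∎

## References

* [Al] W. K. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).
* [AC] H. W. Alt and L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, *J. Reine Angew. Math.* 325 (1981).
* [BC] N. Berestycki and R. Cerf, The random walk penalised by its range in dimensions $d\ge3$, arXiv:1811.04700.
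* [Bo] E. Bolthausen, Localization of a two-dimensional random walk with an attractive path interaction, *Ann. Probab.* 22 (1994).
* [BDV] L. Brasco, G. De Philippis and B. Velichkov, Faber–Krahn inequalities in sharp quantitative form, *Duke Math. J.* 164 (2015).
* [DS] D. De Silva and O. Savin, Almost minimizers of the one-phase free boundary problem, *Comm. Partial Differential Equations* 45 (2020).
* [DFSX1] J. Ding, R. Fukushima, R. Sun and C. Xu, Geometry of the random walk range conditioned on survival among Bernoulli obstacles, arXiv:1806.08319.
* [DFSX2] J. Ding, R. Fukushima, R. Sun and C. Xu, Biased random walk conditioned on survival among Bernoulli obstacles: subcritical phase, arXiv:1904.07433.
* [DV] M. D. Donsker and S. R. S. Varadhan, On the number of distinct sites visited by a random walk, *Comm. Pure Appl. Math.* 32 (1979).
* [F] W. M. Feldman, Quantitative homogenization of principal Dirichlet eigenvalue shape optimizers, arXiv:2209.01446.
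* [LL] G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
* [Po] T. Povel, Confinement of Brownian motion among Poissonian obstacles in $\mathbb R^d$, $d\ge3$, *Probab. Theory Related Fields* 114 (1999).
* [Sz] A.-S. Sznitman, On the confinement property of two-dimensional Brownian motion among Poissonian obstacles, *Comm. Pure Appl. Math.* 44 (1991).
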